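\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Small Scale Creation on the Free Surface of Rotational Water Waves in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the free surface of still water is unstable under smooth rotational perturbations in two dimensions, with or without surface tension and at any depth. We construct a smooth velocity field $v_0$ with compactly supported vorticity such that, for small $\eps$, the solution with flat initial surface and initial velocity $\eps v_0$ either breaks down or has a surface of arbitrarily large $H^{10}$ norm by time $5\eps^{-1}\log\log\eps^{-1}$. In deep water we deduce that a generic smooth initial velocity, however small, leads either to breakdown in finite time or to unbounded growth of the Sobolev norms of the surface, with an algebraic rate.
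\end{abstract}

\section{Introduction}
We study a two-dimensional ideal fluid which lies below a free surface and is subject to gravity. At time $t$ it fills the region
$$
\calD_t=\{x\in\R^2\;|\;-h<x_2<\eta(t,x_1)\},\qquad 0<h\le\infty,
$$
and $\Gamma_t$ denotes the graph of $\eta(t,\cdot)$. Let $u$ be the velocity, $p$ the pressure, $g>0$ the gravitational constant, and $P:=p+gx_2$. The Euler equations read
\begin{equation}\label{eq:euler}
\p_tu+u\cdot\nabla u+\nabla P=0,\qquad \nabla\cdot u=0\qquad\text{in }\calD_t,
\end{equation}
with $u_2=0$ on $\{x_2=-h\}$ if $h<\infty$. On the surface we impose
\begin{equation}\label{eq:bc}
\p_t\eta=u_2-\eta'u_1,\qquad P=g\eta+\sigma\kappa\qquad\text{on }\Gamma_t.
\end{equation}
Here a prime stands for $\p_1$, $\kappa=-(\eta'/\sqrt{1+\eta'^2})'$ is the curvature, and $\sigma\ge0$ is the coefficient of surface tension. The vorticity is $\omega=\p_1u_2-\p_2u_1$.

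When $\omega=0$, the rest state is very stable. For pure gravity waves on deep water, small localized data give almost global solutions by the work of Wu \cite{Wu}, and in fact global ones whose surface decays \cite{IP15,AD,IT16}. Without localization, data of size $\eps$ in a Sobolev space keep this size for times of order $\eps^{-6}$ \cite{DIP}. As stressed in \cite{IP19}, the absence of vorticity is one of the basic assumptions of this global theory. Extended lifespans are known for constant vorticity \cite{IT19,BMM}, for pairs of point vortices \cite{Su}, and for small vorticity in three dimensions \cite{GP}. These works leave open whether the surface stays small for all time when the data are small, smooth and rotational.

It is known that the \emph{vorticity} can develop small scales. Building on the fixed-domain construction of Kiselev and \v Sver\'ak \cite{KS}, Hu, Luo and Yao \cite{HLY} proved double exponential growth of $\nabla\omega$ at the bottom of a periodic layer with surface tension, and Tu \cite{Tu} removed the periodicity. Hu \cite{Hu} adapted the construction of Zlato\v s \cite{Z15} to obtain exponential growth of $\nabla^2\omega$ at the center of a capillary drop. These arguments need $\sigma>0$, and the growth occurs away from the surface, which could remain uniformly smooth. Growth results without surface tension and without a bottom are asked for in \cite{HLY}.

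In this paper we show that the \emph{surface itself} develops small scales. Neither surface tension nor a bottom is needed. Throughout, the initial surface is flat: $\eta(0,\cdot)=0$.

\begin{thm}\label{thm:main}
Let $g>0$, $\sigma\ge0$ and $0<h\le\infty$. There is a divergence-free field $v_0\in H^\infty(\calD_0)$, tangent to $\p\calD_0$ and with compactly supported vorticity, with the following property. For every $M\ge1$ there is $\eps_0>0$ such that, for $0<\eps<\eps_0$, the solution of \eqref{eq:euler}--\eqref{eq:bc} with initial velocity $\eps v_0$ either fails to be regular on $[0,T_\eps]$, where
$$
T_\eps:=5\eps^{-1}\log\log\eps^{-1},
$$
or satisfies
\begin{equation}\label{est:main}
\sup_{t\le T_\eps}\|\eta(t)\|_{H^{10}}>M.
\end{equation}
In the second case, for every $s\ge10$ there is $c_s>0$ independent of $\eps$ such that
\begin{equation}\label{est:mains}
\sup_{t\le T_\eps}\|\eta(t)\|_{H^{s}}\ge c_s\,\eps^{1-s/10}.
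\end{equation}
\end{thm}

In deep water this leads to growth in infinite time. Let $\calX$ be the Fr\'echet space of divergence-free fields in $H^\infty(\R^2_-)$, where $\R^2_-=\{x_2<0\}$.

\begin{thm}\label{thm:generic}
Let $g>0$, $\sigma\ge0$ and $h=\infty$. There are an integer $s_0$ and a residual subset of $\calX$ such that, for each initial velocity in this subset, either there is no global regular solution of \eqref{eq:euler}--\eqref{eq:bc}, or
\begin{equation}\label{est:generic}
\sup_{t\ge0}\frac{\|\eta(t)\|_{H^s}}{(1+t)^{\gamma}}=\infty\qquad\text{for all integers }s\ge s_0\text{ and all }\gamma<\frac{s}{10}-1.
\end{equation}
In particular, such initial velocities exist in every neighborhood of zero in $\calX$.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item Regular solutions are solutions of high Sobolev regularity whose surface is a graph. The definition is in Section \ref{sec:sym}.
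\item Small scales in $\omega$ do not by themselves force small scales in $\eta$. A horizontal shear flow has a flat surface, however rough its vorticity is.
\item We do not decide which alternative occurs in either theorem, and we have not optimized the index $10$. Theorem \ref{thm:generic} uses perturbations placed far from the origin, so it does not give infinite-time growth for the particular data $\eps v_0$.
\end{enumerate}
\end{rmk}

The closest earlier result on the surface is due to Langella, Maspero, Murgante and Terracina \cite{LMMT}. They treat periodic pure gravity waves on deep water with a fixed nonzero constant vorticity satisfying a rationality condition. For each large $s$ they find data which are small in $H^s$ and become large in the same norm, on a time scale $\eps^{-2}\log\eps^{-1}$. These data perturb a Couette flow and contain high-frequency modes from the start. Theorem \ref{thm:main} concerns the rest state. Its data are multiples of one profile, and so are small in all Sobolev norms at once. It also has a shorter time scale and allows any depth and surface tension. The growth in \cite{LMMT} is large but finite, whereas that in Theorem \ref{thm:generic} is unbounded.

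\subsection{Strategy of the Proof}
We start from the method of \cite{Hu}, which goes back to \cite{HLY}. The conserved energy keeps the free boundary near its rest position. The velocity is then a Biot--Savart field of a fixed domain plus a harmonic error controlled by the energy, and a hyperbolic flow with logarithmically large strain overcomes this error. In those works the hyperbolic point is kept away from the free boundary. We place it on the surface.

We argue by contradiction and assume that $\eta$ stays bounded in $H^{10}$. No bound on the velocity is assumed. In Section \ref{sec:conf} we combine this assumption with the energy to show that $\eta$ and $\p_t\eta$ are small in lower norms.

The resulting bound on the velocity of the waves is $\eps^{1/2}$, much larger than the vortical velocity $\eps$. However, the wave velocity is, to leading order, the time derivative of a small displacement. In Section \ref{sec:bs} we pass to coordinates which follow this displacement, in the spirit of the Lagrangian mean of \cite{AM} and of the coordinates in \cite{Wu}. The error then drops to order $\eps$, and we obtain an approximate Biot--Savart law down to the scale $\eps^6$.

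In Section \ref{sec:main} we use this law to drive a region of maximal vorticity towards the origin at a double exponential rate. The mechanism is that of \cite{KS}, and the idea of a shrinking region which sustains its own collapse is taken from Zlato\v s \cite{Z25}. The contradiction comes from the dynamic boundary condition. It shows that surface particles obey a second order equation, which is almost linear near the origin if the surface is smooth. The Wronskian of two such particles is therefore almost constant, whereas the collapse forces it to decrease by a large factor.

Section \ref{sec:generic} derives Theorem \ref{thm:generic} from translation invariance and Baire's theorem. For generic growth in the Euler equations without a free surface, see \cite{AS}.

We write $B_r$ for the disk of radius $r$ centered at the origin, $B_r^-=B_r\cap\R^2_-$, $Q=\{x_1>0,\ x_2<0\}$ and $\nabla^\perp=(-\p_2,\p_1)$. The constants $C,C_0,C_1$ are universal. Unless stated otherwise, the constant in $A\lesssim B$ may depend on $g,\sigma,h,M$ and on Lebesgue exponents, but not on $\eps$ or on time. The same applies to the threshold in the phrase ``$\eps$ is small''. Multiplying all lengths by $\mu$ replaces $(g,\sigma,h)$ by $(\mu g,\mu^3\sigma,\mu h)$, leaves time unchanged, and changes Sobolev norms by bounded factors. We therefore assume that $h\ge10$.

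\section{Symmetry and Conservation Laws}\label{sec:sym}
We first fix the class of solutions. Let $k\ge10$ be a large integer.

\begin{defn}
A solution of \eqref{eq:euler}--\eqref{eq:bc} is regular on $[0,T]$ if $\inf(\eta+h)>0$ and
$$
\sup_{t\le T}\big(\|\eta(t)\|_{H^{k+2}(\R)}+\|u(t)\|_{H^k(\calD_t)}+\|\nabla P(t)\|_{L^2(\calD_t)}\big)<\infty.
$$
It satisfies the Taylor sign condition if $g-\p_2P$ has a positive lower bound on $\Gamma_t$ for $t\in[0,T]$.
\end{defn}

For the local theory of rotational free-surface flows we refer to \cite{ITT,OT02,OT03,CS,SZ,ZZ,CL}. It provides a regular solution for a short time from small $H^\infty$ data. The only part of it used in our proofs is uniqueness: \emph{for $k$ large enough, two regular solutions with the same data coincide, provided that $\sigma>0$ or that both satisfy the Taylor sign condition.} We fix such a $k$.

\begin{lem}\label{lem:sym}
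Let $(\eta,u)$ be a regular solution satisfying the Taylor sign condition. If $\eta$ and $u_2$ are even in $x_1$ and $u_1$ is odd in $x_1$ at $t=0$, then the same is true at all times. In this case $\omega$ is odd in $x_1$, and no particle crosses the line $x_1=0$.
\end{lem}
\begin{proof}
The mirror image of the solution in the line $x_1=0$ is a regular solution with the same data, and it satisfies the Taylor sign condition. Hence it equals the solution.
\end{proof}

The following conservation laws are standard.

\begin{prop}\label{prop:cons}
For a regular solution, $\omega$ is constant along particle paths, and all of its $L^q$ norms are conserved. So is the energy
$$
\frac12\int_{\calD_t}|u|^2\,dx+\frac g2\int_\R\eta^2\,dx_1+\sigma\int_\R\big(\sqrt{1+\eta'^2}-1\big)\,dx_1.
$$
\end{prop}

We will work with the following data.

\begin{defn}\label{def:data}
Let $f$ be smooth on $\overline{\R^2_-}$, supported in $B_1$ and odd in $x_1$, with $0\le f\le1$ in $Q$. Let $\psi_0$ solve $\Delta\psi_0=f$ in $\calD_0$ and $\psi_0=0$ on $\p\calD_0$, with $\nabla\psi_0\in L^2$. We set $v_0=\nabla^\perp\psi_0$ and call $(\eta,u)(0)=(0,\eps v_0)$ admissible data of size $\eps$.
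\end{defn}

Elliptic regularity gives $v_0\in H^\infty(\calD_0)$, and these data have the symmetry of Lemma \ref{lem:sym}. By the Poincar\'e inequality in $\{-1<x_2<0\}$, we have $\|\nabla\psi_0\|_{L^2}^2=-\int f\psi_0\le C\|\nabla\psi_0\|_{L^2}$. Thus a regular solution with admissible data satisfies $\p_t\eta(0)=0$ and
\begin{equation}\label{est:energy}
\|u\|_{L^2}+\|\omega\|_{L^2\cap L^\infty}\le C\eps,\qquad\|\eta\|_{L^2}\le Cg^{-1/2}\eps.
\end{equation}
It will be important that $C$ does not depend on $f$.

\section{A Confinement Lemma for the Surface and Its Velocity}\label{sec:conf}
Suppose that a regular solution with admissible data satisfies
\begin{equation}\label{hyp}
\sup_{t\le T}\|\eta(t)\|_{H^{10}}\le M.
\end{equation}
We show that the surface is then nearly flat and moves slowly, with bounds independent of $T$.

\begin{lem}\label{lem:conf}
Let $(\eta,u)$ be a regular solution on $[0,T]$ with admissible data of size $\eps$, and assume \eqref{hyp}. If $\eps$ is small, then for $t\in[0,T]$ and $2\le q<\infty$,
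\begin{gather}
\|\eta\|_{H^3}\lesssim\eps^{7/10},\qquad \|\p_t\eta\|_{H^{-1/2}}\le C\eps,\label{est:conf1}\\
\|\eta\|_{H^5}+\|\p_t\eta\|_{H^3}+\|u\|_{W^{1,q}(\calD_t)}+\|\nabla P\|_{C^{1/2}(\Gamma_t)}\lesssim\eps^{1/2}.\label{est:conf2}
\end{gather}
Moreover, the solution has the symmetry of Lemma \ref{lem:sym}, and $0\le\omega\le\eps$ where $x_1>0$.
\end{lem}

The proof uses two auxiliary lemmas, neither of which requires smallness or symmetry.

\begin{lem}\label{lem:ell}
Consider a regular solution at a time when $\|\eta\|_{H^5}\le K$ and $\eta+h\ge5$. Set
$$
N=\|u\|_{L^2}+\|\omega\|_{L^2\cap L^\infty}+\|\p_t\eta\|_{H^2}.
$$
Then, with constants depending only on $K,g,\sigma$ and $q\in[2,\infty)$,
\begin{gather}
\|\p_t\eta\|_{H^{-1/2}}\lesssim\|u\|_{L^2},\qquad \|u\|_{W^{1,q}(\calD_t)}\lesssim N,\label{est:ell1}\\
\|\nabla P\|_{L^2(\calD_t)}+\|\p_t^2\eta\|_{L^2}\lesssim N^2+\|\eta\|_{H^4},\qquad
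\|\nabla P\|_{C^{1/2}(\Gamma_t)}\lesssim N^2+\|\eta\|_{H^5}.\label{est:ell2}
\end{gather}
The constant in the first inequality of \eqref{est:ell1} is universal if $\|\eta'\|_{L^\infty}\le1$.
\end{lem}

\begin{proof}
Let $S=\{\eta-1<x_2<\eta\}$. Any $\phi\in H^{1/2}(\R)$ is the trace on $\Gamma_t$ of a function $\Phi$ which vanishes on the lower edge of $S$ and satisfies $\|\nabla\Phi\|_{L^2(S)}\le C(1+\|\eta'\|_{L^\infty})\|\phi\|_{H^{1/2}}$. By \eqref{eq:bc} and the divergence theorem, $\int\phi\,\p_t\eta\,dx_1=\int_Su\cdot\nabla\Phi\,dx$. This proves the first inequality.

Next, write $u=\nabla^\perp\psi$. Then $\Delta\psi=\omega$, the trace of $\psi$ on $\Gamma_t$ has $x_1$-derivative $\p_t\eta$, and $\psi$ is constant on the bottom if there is one. Cover $\calD_t$ by boxes of unit size with bounded overlap. On each box, subtract a constant from $\psi$ and apply the interior or boundary $W^{2,q}$ estimate \cite[Theorems 9.11 and 9.13]{GT}. The lower order term is controlled by the Sobolev and Poincar\'e inequalities. Summing the $q$-th powers and using $\ell^2\subset\ell^q$, we get
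$$
\|u\|_{W^{1,q}}\lesssim\|\omega\|_{L^q}+\|u\|_{L^2}+\|\p_t\eta\|_{W^{1,q}}\lesssim N.
$$
In particular, $\|u\|_{L^\infty}\lesssim N$.

For the pressure, let $P_0=g\eta+\sigma\kappa$, so that $\|P_0\|_{H^2}\lesssim\|\eta\|_{H^4}$ and $\|P_0\|_{W^{2,4}}\lesssim\|\eta\|_{H^5}$. Put $\tilde P=P_0(x_1)\zeta(x_2-\eta)$, where $\zeta\in C_c^\infty(-1,1)$ and $\zeta(0)=1$. The field $\p_tu\in L^2$ is divergence-free and tangent to the bottom, while $P-\tilde P$ vanishes on $\Gamma_t$. Hence
$$
\int_{\calD_t}\p_tu\cdot\nabla(P-\tilde P)\,dx=0,
$$
where Hardy's inequality justifies the integration by parts at infinity. By \eqref{eq:euler},
$$
\|\nabla P\|_{L^2}\lesssim\|u\cdot\nabla u\|_{L^2}+\|\nabla\tilde P\|_{L^2}\lesssim N^2+\|\eta\|_{H^4}.
$$
Since $\Delta P=-\sum_{i,j}\p_iu_j\p_ju_i$, we also have $\|\Delta P\|_{L^2\cap L^4}\lesssim N^2$. The same local estimates, now applied to $P-\tilde P$, give
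$$
\|\nabla P\|_{H^1(S)}\lesssim N^2+\|\eta\|_{H^4},\qquad\|\nabla P\|_{W^{1,4}(S)}\lesssim N^2+\|\eta\|_{H^5}.
$$
These control $\nabla P$ in $L^2(\Gamma_t)$ and in $C^{1/2}(\Gamma_t)$ respectively.

Finally, differentiate the identity $x_2(t)=\eta(t,x_1(t))$ twice along a surface particle, whose acceleration is $-\nabla P$. This gives
$$
\p_t^2\eta=-\p_2P+\eta'\p_1P-2u_1\p_t\eta'-u_1^2\eta''\qquad\text{on }\Gamma_t,
$$
and the bound for $\p_t^2\eta$ follows.
\end{proof}

The second lemma is a form of the Landau--Kolmogorov inequality. Let $\Delta_j$, $j\ge0$, be the inhomogeneous Littlewood--Paley projections on $\R$.

\begin{lem}\label{lem:LK}
Let $A_j=\sup_{t\le T}\|\Delta_j\eta\|_{L^2}$ and $B=\sup_{t\le T}\|\p_t^2\eta\|_{L^2}$. Then
$$
\sup_{t\le T}\|\Delta_j\p_t\eta\|_{L^2}\le\|\Delta_j\p_t\eta(0)\|_{L^2}+3(A_jB)^{1/2}.
$$
\end{lem}
\begin{proof}
Fix $\theta>0$. If $t\ge\theta$, Taylor's formula on $[t-\theta,t]$ gives $\|\Delta_j\p_t\eta(t)\|_{L^2}\le2A_j/\theta+\theta B$. If $t<\theta$, the same quantity is at most $\|\Delta_j\p_t\eta(0)\|_{L^2}+\theta B$. It remains to optimize in $\theta$.
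\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conf}]
Interpolation between \eqref{est:energy} and \eqref{hyp} gives $\|\eta\|_{H^m}\lesssim\eps^{1-m/10}$ for $0\le m\le10$. For small $\eps$, Lemma \ref{lem:ell} therefore applies with $K=1$ and $\|\eta'\|_{L^\infty}\le1$. This proves \eqref{est:conf1}.

Let $Y=\sup_{t\le T}\|\p_t\eta\|_{H^3}$, which is finite for a regular solution. Then $N\lesssim\eps+Y$, and \eqref{est:ell2} gives $B\lesssim\eps^{3/5}+Y^2$. We have $A_j\lesssim\min(\eps,2^{-10j})$ and $\p_t\eta(0)=0$, so Lemma \ref{lem:LK} yields
$$
Y\lesssim B^{1/2}\sum_{j\ge0}2^{3j}\min(\eps^{1/2},2^{-5j})\lesssim\eps^{1/5}B^{1/2}\lesssim\eps^{1/2}+\eps^{1/5}Y.
$$
For small $\eps$ the last term can be absorbed. Hence $Y+N\lesssim\eps^{1/2}$, and \eqref{est:conf2} follows from Lemma \ref{lem:ell}.

In particular $g-\p_2P\ge g/2$ on $\Gamma_t$, so Lemma \ref{lem:sym} applies. The bounds on $\omega$ hold because it is transported and particles do not cross the axis.
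\end{proof}

We end this section with the equation of motion of the surface particles.

\begin{lem}\label{lem:particle}
In the setting of Lemma \ref{lem:conf}, the horizontal position $\xi(t)$ of every surface particle satisfies
\begin{equation}\label{eq:particle}
\ddot\xi=-\calF(t,\xi)\,\xi,\qquad\text{where }\sup_{t\le T}\|\calF(t,\cdot)\|_{C^{1/2}(\R)}\lesssim1.
\end{equation}
\end{lem}
\begin{proof}
We have $\ddot\xi=-\p_1P$. Differentiating the second condition of \eqref{eq:bc} along $\Gamma_t$ gives
$$
\p_1P=(g-\p_2P)\eta'+\sigma\kappa'.
$$
Since $\eta$ and $\kappa$ are even, \eqref{eq:particle} holds with
$$
\calF(t,x_1)=\big(g-\p_2P|_{\Gamma_t}\big)\int_0^1\eta''(t,\theta x_1)\,d\theta+\sigma\int_0^1\kappa''(t,\theta x_1)\,d\theta.
$$
The bound follows from \eqref{est:conf2} and the embedding $H^1(\R)\subset C^{1/2}(\R)$.
\end{proof}

\section{An Approximate Biot--Savart Law at the Surface}\label{sec:bs}
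Throughout this section we keep the assumptions of Lemma \ref{lem:conf}. We begin with the new coordinates. Define $b=(b_1,b_2)$ on $\overline{\R^2_-}$ through its Fourier transform in $X_1$:
$$
\hat b_1(t,\nu,X_2)=i\,\mathrm{sgn}(\nu)\,e^{|\nu|X_2}\hat\eta(t,\nu),\qquad\hat b_2(t,\nu,X_2)=e^{|\nu|X_2}\hat\eta(t,\nu).
$$
Then $\dv b=\curl b=0$ and $b_2(t,X_1,0)=\eta(t,X_1)$. This is the displacement of the fluid in a linear deep-water wave with elevation $\eta$. To match the surface exactly, we add a quadratic correction and set
\begin{equation}\label{def:Theta}
\begin{split}
\beta(t,X_1)&=\eta\big(t,X_1+b_1(t,X_1,0)\big)-\eta(t,X_1),\\
\Theta(t,X)&=X+b(t,X)+\big(0,\beta(t,X_1)\big).
\end{split}
\end{equation}
Thus $\Theta(t,X_1,0)\in\Gamma_t$, and $\Theta(0,\cdot)$ is the identity. We check below that $\Theta(t,\cdot)$ is a diffeomorphism. In the coordinates $X\in\overline{B_2^-}$, the particle velocity and the vorticity are
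\begin{equation}\label{def:v}
v=(D\Theta)^{-1}(u\circ\Theta-\p_t\Theta),\qquad w=\omega\circ\Theta.
\end{equation}
In particular, $w$ is constant along the trajectories of $v$. For $\rho>0$ we put
\begin{equation}\label{def:Omega}
\Omega(t,\rho)=\frac4{\pi\eps}\int_{Q\cap\{\rho<|Y|<2\}}\frac{Y_1|Y_2|}{|Y|^4}\,w(t,Y)\,dY.
\end{equation}
The next proposition plays the role of \cite[Lemma 3.1]{KS} and \cite[Proposition 4.1]{Hu}.

\begin{prop}\label{prop:key}
There is a universal constant $C_0\ge1$ such that, if $\eps$ is small, then
\begin{equation}\label{eq:key}
\big|\eps^{-1}v(t,X)-\Omega(t,|X|)\,(-X_1,X_2)\big|\le C_0|X|
\end{equation}
for all $t\in[0,T]$ and all $X\in\overline Q$ with $\eps^6\le|X|\le1$. Moreover, $0\le w\le\eps$ in $Q\cap B_2$.
\end{prop}

The constant $C_0$ depends neither on $M$ nor on the profile $f$. We first estimate the errors created by the change of coordinates, and then prove the proposition.

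\subsection{Removal of the Wave Motion}

\begin{lem}\label{lem:v}
For small $\eps$, the map $\Theta(t,\cdot)$ is a diffeomorphism of $\overline{\R^2_-}$ onto $\{x_2\le\eta\}$. It commutes with reflection in the vertical axis and maps $Q$ into $\{x_1>0\}$. We have $v_2=0$ on $\{X_2=0\}$ and $v_1=0$ on $\{X_1=0\}$. Furthermore, for $2\le q<\infty$,
\begin{equation}\label{est:v}
\|v\|_{L^2(B_2^-)}\le C\eps,\qquad\|\dv v\|_{L^q(B_2^-)}+\|\curl v-w\|_{L^q(B_2^-)}\lesssim\eps^{6/5}.
\end{equation}
\end{lem}

\begin{proof}
By the Fourier formula for $b$, the Cauchy--Schwarz inequality and Lemma \ref{lem:conf},
\begin{equation}\label{est:b}
\|b\|_{C^2}\lesssim\|\eta\|_{H^3}\lesssim\eps^{7/10},\qquad\|\p_tb\|_{C^2}\lesssim\|\p_t\eta\|_{H^3}\lesssim\eps^{1/2}.
\end{equation}
Since $\int_{-2}^0e^{2|\nu|X_2}dX_2\le C(1+|\nu|)^{-1}$, Plancherel's theorem also gives
\begin{equation}\label{est:bL2}
\|\p_tb\|_{L^2(B_2^-)}\le C\|\p_t\eta\|_{H^{-1/2}}\le C\eps.
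\end{equation}
The chain rule shows that $\|\beta\|_{C^2}\lesssim\eps^{7/10}$. Moreover, with $b_1$ evaluated at $X_2=0$,
$$
\p_t\beta=(\p_t\eta)(X_1+b_1)-(\p_t\eta)(X_1)+\eta'(X_1+b_1)\,\p_tb_1,
$$
and therefore
\begin{equation}\label{est:beta}
\|\p_t\beta\|_{C^1}\lesssim\|\p_t\eta\|_{C^2}\|b\|_{C^1}+\|\eta\|_{C^2}\|\p_tb\|_{C^1}\lesssim\eps^{6/5}.
\end{equation}

We have shown that $\|\Theta-\mathrm{id}\|_{C^2}\lesssim\eps^{7/10}$. As $\Theta$ maps $\{X_2=0\}$ onto $\Gamma_t$, it is a diffeomorphism onto the region below $\Gamma_t$. Since $h\ge10$, it maps $B_2^-$ into $\calD_t$. Because $\eta$ is even, $b_1$ is odd in $X_1$, while $b_2$ and $\beta$ are even. This gives the claims about the reflection, about $Q$ and about $v_1$. Surface particles remain on the surface, so $v_2=0$ on $\{X_2=0\}$.

From \eqref{def:v},
$$
v-(u\circ\Theta-\p_tb)=\big((D\Theta)^{-1}-I\big)(u\circ\Theta-\p_t\Theta)-(0,\p_t\beta).
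$$
By \eqref{est:conf2}, \eqref{est:b} and \eqref{est:beta}, the right side has $W^{1,q}(B_2^-)$ norm $\lesssim\eps^{7/10}\eps^{1/2}=\eps^{6/5}$. In the same way,
$$
\|\nabla(u\circ\Theta)-(\nabla u)\circ\Theta\|_{L^q(B_2^-)}\lesssim\eps^{6/5}.
$$
The field $\p_tb$ has zero divergence and zero curl, so the second bound of \eqref{est:v} follows. The first follows from the same identity, \eqref{est:energy} and \eqref{est:bL2}, once $\eps$ is so small that the term of order $\eps^{6/5}$ is at most $\eps$.
\end{proof}

\subsection{Proof of the Key Proposition}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We fix $t$ and drop it from the notation. The bounds on $w$ follow from Lemmas \ref{lem:conf} and \ref{lem:v}.

Extend $v_1$ evenly, and $v_2$ and $w$ oddly, across $\{X_2=0\}$. Since $v_2$ vanishes on this line, the extended field lies in $W^{1,q}(B_2)$ and satisfies \eqref{est:v} on the whole disk. The function $w$ is now odd in both variables. Define the main term and the error by
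$$
U(X)=\int_{B_2}\mathcal K(X-Y)\,w(Y)\,dY,\qquad \mathcal K(Y)=\frac{(-Y_2,Y_1)}{2\pi|Y|^2},\qquad e=v-U.
$$
By symmetry $v(0)=U(0)=0$, and hence $e(0)=0$.

To estimate $e$, take $q=120$ and let
$$
e^{r}=\nabla\Delta^{-1}(\mathbf 1_{B_2}\dv e)+\nabla^\perp\Delta^{-1}(\mathbf 1_{B_2}\curl e),
$$
where $\Delta^{-1}$ is the Newtonian potential. We have $\dv e=\dv v$ and $\curl e=\curl v-w$ in $B_2$. The Calder\'on--Zygmund and Morrey inequalities therefore give $\|e^r\|_{C^{59/60}(B_2)}\lesssim\eps^{6/5}$.

The field $e-e^r$ has zero divergence and curl in $B_2$, so it is harmonic there. For small $\eps$ its $L^2(B_2)$ norm is at most $C\eps$, by \eqref{est:v} and $|w|\le\eps$. Hence its gradient is at most $C\eps$ on $B_1$. For $|X|\ge\eps^6$ we also have $\eps^{6/5}|X|^{59/60}\le\eps^{11/10}|X|$. Consequently, for small $\eps$,
\begin{equation}\label{est:e}
|e(X)|=|e(X)-e(0)|\le C\eps|X|\qquad\text{if }\eps^6\le|X|\le1.
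\end{equation}

For the main term, write $U(X)=\int_{B_2}[\mathcal K(X-Y)-\mathcal K(-Y)]\,w(Y)\,dY$. The region $|Y|\le2|X|$ contributes at most $C\eps|X|$. For $|Y|>2|X|$ the bracket equals $D\mathcal K(Y)X+O(|X|^2|Y|^{-3})$, and the remainder again contributes at most $C\eps|X|$. Here
$$
D\mathcal K(Y)=\frac1{2\pi|Y|^4}\begin{pmatrix}2Y_1Y_2&Y_2^2-Y_1^2\\ Y_2^2-Y_1^2&-2Y_1Y_2\end{pmatrix}.
$$
The off-diagonal entries integrate to zero against $w$, and the diagonal entries give $\eps\,\Omega(2|X|)(-X_1,X_2)$. Since $|\Omega(2|X|)-\Omega(|X|)|\le C$, this and \eqref{est:e} prove \eqref{eq:key}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}
We fix the universal constants
\begin{equation}\label{def:const}
C_1=3C_0,\qquad z_0=\tfrac13e^{-4\pi C_1},\qquad L=8C_1/z_0,\qquad\ell_0=15(L+2C_1+1).
\end{equation}
Choose $f$ as in Definition \ref{def:data} with
$$
f=1\quad\text{on }[\tfrac13e^{-\ell_0},\tfrac13]\times[-\tfrac13,0].
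$$
This determines $v_0$. The choice is not circular, since $C_0$ does not depend on $f$.

Assume that the solution with initial velocity $\eps v_0$ is regular on $[0,T]$ and satisfies \eqref{hyp}, with $\eps$ small. Our aim is to show that $T<T_\eps$. We use the slow time $\tau=\eps t$ and suppress the time argument of $\Omega$. Since $0\le w\le\eps$ in $Q\cap B_2$,
\begin{equation}\label{est:Omega}
\Omega\ge0,\qquad0\le\Omega(\rho_1)-\Omega(\rho_2)\le\frac2\pi\log\frac{\rho_2}{\rho_1}\qquad\text{for }0<\rho_1\le\rho_2.
\end{equation}

\subsection{Collapse of a Vortex Region}
Define an inner scale $r(\tau)$ and an outer scale $R(\tau)$ by
\begin{equation}\label{def:rR}
\frac{d\log r}{d\tau}=-\Omega(3r)+2C_1,\qquad\frac{d\log R}{d\tau}=-\Omega(R)-L,\qquad r(0)=\tfrac13e^{-\ell_0},\quad R(0)=\tfrac13.
\end{equation}
These equations are uniquely solvable on $[0,\eps T]$, because $\Omega$ is continuous in time and Lipschitz in $\log\rho$. Note that $R\le1/3$. Let $\ell=\log(R/r)$ and
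$$
\calO(\tau)=\Big\{X\;\Big|\;r\le X_1\le R,\ \ 0\le-X_2\le X_1\Big(2-\frac{X_1}R\Big)\Big\}.
$$
Let $\tau_*$ be the first time at which $r=\eps^6$, and set $\tau_*=\eps T$ if there is no such time.

\begin{lem}\label{lem:collapse}
For $\tau\in[0,\tau_*]$ we have $w=\eps$ on $\calO(\tau)$, $\ell(\tau)\ge\ell_0e^{\tau/4}$, and
\begin{equation}\label{est:sector}
\Omega(\rho_1)-\Omega(\rho_2)\ge\frac1\pi\log\frac{\rho_2}{\rho_1}\qquad\text{for }2r\le\rho_1\le\rho_2\le R.
\end{equation}
In particular, $\tau_*<5\log\log\eps^{-1}$ for small $\eps$.
\end{lem}

\begin{proof}
Call a time $\tau\le\tau_*$ \emph{good} if $w=\eps$ on $\calO(\tau)$ and $\ell(\tau)\ge\ell_0$. The time $0$ is good. We first derive some inequalities at a good time.

The sector $\{0\le-X_2\le X_1,\ 2r\le|X|\le R\}$ lies in $\calO(\tau)$, and $\frac4\pi\int_0^{\pi/4}\sin\theta\cos\theta\,d\theta=\frac1\pi$. This gives \eqref{est:sector}. Since $\frac1\pi-\frac14>\frac1{15}$, it follows that
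\begin{equation}\label{est:ell}
\frac{d\ell}{d\tau}=\Omega(3r)-\Omega(R)-L-2C_1\ge\frac{\ell-\log3}\pi-L-2C_1\ge\frac\ell4.
\end{equation}

On $\calO(\tau)$ we have $\eps^6\le|X|\le3X_1\le1$. By Proposition \ref{prop:key}, a particle in this set satisfies
\begin{equation}\label{est:logs}
\Big|\frac{d\log X_1}{d\tau}+\Omega(|X|)\Big|\le C_1,\qquad\text{and}\qquad\Big|\frac{d\log|X_2|}{d\tau}-\Omega(|X|)\Big|\le C_1\quad\text{if }|X_2|\ge X_1.
\end{equation}
We claim that particles cross the three sides of $\calO(\tau)$ below the surface strictly outwards.

On the side $X_1=r$ we have $|X|\le3r$, so
\begin{equation}\label{est:left}
\frac d{d\tau}\log\frac{X_1}r\le-C_1<0.
\end{equation}
On the side $X_1=R$ we have $|X|\ge R$, so
\begin{equation}\label{est:right}
\frac d{d\tau}\log\frac{X_1}R\ge L-C_1>0.
\end{equation}
On the curved side, put $z=X_1/R\in(0,1]$, so that $|X_2|=X_1(2-z)\ge X_1$. By \eqref{def:rR}, \eqref{est:logs} and $\Omega(R)\ge0$, we have $\frac{d}{d\tau}\log z\ge L-\Omega(|X|)-C_1$. Since $\frac z2\le\frac z{2-z}\le1$,
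\begin{equation}\label{est:curved}
\begin{split}
\frac d{d\tau}\log\frac{|X_2|}{X_1(2-z)}&\ge2\Omega(|X|)-2C_1+\frac z{2-z}\big(L-\Omega(|X|)-C_1\big)\\
&\ge\Omega(|X|)+\frac{Lz}2-3C_1\ge C_1.
\end{split}
\end{equation}
To see the last step, note that $Lz/2\ge4C_1$ if $z\ge z_0$. If $z\le z_0$, then \eqref{est:sector} gives $\Omega(|X|)\ge\Omega(3X_1)\ge\frac1\pi\log\frac1{3z}\ge4C_1$.

Suppose now that all times in $[0,\tau']$ are good, where $\tau'<\tau_*$. By continuity and compactness, the derivatives in \eqref{est:ell} and \eqref{est:left}--\eqref{est:curved} keep their strict signs on a longer interval $[0,\tau'']$. On this interval $\ell$ increases. Moreover, a particle in $\calO(\tau)$ with $\tau\le\tau''$ cannot leave the moving region when followed backwards in time, because of these signs and because the line $X_2=0$ is invariant. It therefore started in $\calO(0)$, where $w=\eps$. So all times in $[0,\tau'']$ are good. The set of good times is closed, and hence all times in $[0,\tau_*]$ are good.

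Integrating \eqref{est:ell} gives $\ell\ge\ell_0e^{\tau/4}$. Thus $\eps^6\le r(\tau_*)\le\exp(-e^{\tau_*/4})$, which means that $\tau_*\le4\log(6\log\eps^{-1})$. This implies the last assertion.
\end{proof}

\subsection{The Wronskian of Two Surface Particles}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We claim that $r(\tau_*)>\eps^6$. Granting this, we have $\tau_*=\eps T$, and Lemma \ref{lem:collapse} gives $T<T_\eps$. Hence every regular solution on $[0,T_\eps]$ with our data satisfies \eqref{est:main}. Estimate \eqref{est:mains} then follows from \eqref{est:energy} and the inequality
$$
\|\eta\|_{H^{10}}\le\|\eta\|_{L^2}^{1-10/s}\|\eta\|_{H^s}^{10/s}.
$$

To prove the claim, suppose that $r(\tau_*)=\eps^6$. Choose $\tau_0<\tau_*$ with $r(\tau_0)=\eps^5$, and let $t_0=\tau_0/\eps$. Consider the two surface particles whose $X$-coordinates $(y_1(t),0)$ and $(y_2(t),0)$ satisfy
$$
y_1(t_0)=\eps^5,\qquad y_2(t_0)=e^{\ell_0}\eps^5.
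$$
Then $0<y_1<y_2$ at all times, and $y_2(t_0)\le R(\tau_0)$ by Lemma \ref{lem:collapse}. Dots will denote derivatives in the original time $t$.

\textbf{Step 1: the motion in the new coordinates.}
By \eqref{est:left}, we have $y_1\le r$ for $\tau_0\le\tau\le\tau_*$. So there is a first time $t_1\in(t_0,\tau_*/\eps]$ at which $y_1=\eps^6$. On $[t_0,t_1]$, as long as $y_2\le1$, Proposition \ref{prop:key} gives
\begin{equation}\label{est:y}
\big|\dot y_i/y_i+\eps\,\Omega(y_i)\big|\le C_0\eps,\qquad i=1,2.
\end{equation}
In particular $\dot y_i/y_i\le C_0\eps$. Set $\lambda=(\log\eps^{-1})^{5C_0}$. Since $\tau_*<5\log\log\eps^{-1}$, we obtain
\begin{equation}\label{est:ysize}
y_i(t)\le\lambda y_i(t_0)\quad\text{on }[t_0,t_1],\qquad y_1(t_1)=\eps\,y_1(t_0),\qquad t_1-t_0\lesssim\lambda/\eps.
\end{equation}
This also shows that $y_2\le1$ on the whole interval.

By \eqref{est:Omega} and \eqref{est:y}, we have $|\dot y_i/y_i|\lesssim\eps\log\eps^{-1}\le\eps\lambda$ on $[t_0,t_1]$. At $t=t_0$, we apply \eqref{est:sector} with $\rho_1=2r$ and $\rho_2=y_2$ to get
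\begin{equation}\label{est:gap}
\frac{\dot y_2}{y_2}-\frac{\dot y_1}{y_1}\ge\eps\Big(\frac{\ell_0-\log2}\pi-2C_0\Big)\ge2\eps.
\end{equation}

\textbf{Step 2: return to the physical coordinates.}
As $b_1$ is odd in $X_1$, the horizontal positions of the two particles are
$$
\xi_i=y_i+b_1(t,y_i,0)=y_i\,e^{m(t,y_i)},\qquad m(t,y):=\log\Big(1+\int_0^1\p_1b_1(t,\theta y,0)\,d\theta\Big).
$$
By \eqref{est:b}, we have $|m|\lesssim\eps^{7/10}$ and $|\p_ym|+|\p_t\p_ym|\lesssim1$. Now
$$
\dot\xi_i/\xi_i=\dot y_i/y_i+\p_tm(t,y_i)+\p_ym(t,y_i)\,\dot y_i,
$$
and $|\dot y_i|\le y_2$. Hence, on $[t_0,t_1]$,
\begin{equation}\label{est:transfer}
\Big|\Big(\frac{\dot\xi_2}{\xi_2}-\frac{\dot\xi_1}{\xi_1}\Big)-\Big(\frac{\dot y_2}{y_2}-\frac{\dot y_1}{y_1}\Big)\Big|\lesssim y_2\lesssim\lambda\eps^5.
\end{equation}

\textbf{Step 3: the contradiction.}
Let
$$
W=\xi_1\dot\xi_2-\xi_2\dot\xi_1=\xi_1\xi_2\Big(\frac{\dot\xi_2}{\xi_2}-\frac{\dot\xi_1}{\xi_1}\Big),\qquad\Pi=y_1(t_0)\,y_2(t_0).
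$$
From \eqref{est:ysize}--\eqref{est:transfer} and the bound $|\dot y_i/y_i|\lesssim\eps\lambda$, we find for small $\eps$ that
\begin{equation}\label{est:Wends}
W(t_0)\ge\tfrac12\eps\Pi,\qquad|W(t_1)|\lesssim\eps\lambda\,y_1(t_1)y_2(t_1)\le\eps^2\lambda^2\Pi.
\end{equation}
On the other hand, Lemma \ref{lem:particle} gives
$$
|\dot W|=\xi_1\xi_2\,|\calF(t,\xi_2)-\calF(t,\xi_1)|\lesssim y_1y_2^{3/2}\lesssim\lambda^{5/2}\eps^{5/2}\Pi.
$$
Integrating over $[t_0,t_1]$ and using \eqref{est:Wends}, we arrive at
$$
\eps\lesssim\eps^2\lambda^2+\eps^{3/2}\lambda^{7/2}.
$$
Since $\lambda$ is a fixed power of $\log\eps^{-1}$, this fails for small $\eps$. The claim follows.
\end{proof}

\begin{rmk}
The proof also gives growth of the vorticity gradient. We have shown that $\tau_*=\eps T$ whenever \eqref{hyp} holds. Since $w=\eps$ at $(r,0)$ and $w=0$ at the origin, it follows that
$$
\|\nabla\omega(t)\|_{L^\infty}\ge\eps\exp(e^{\eps t/4})
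$$
for as long as the solution is regular and $\|\eta\|_{H^{10}}$ has not exceeded $M$. We make no claim about $\nabla\omega$ after that time.
\end{rmk}

\section{Generic Growth in Deep Water}\label{sec:generic}
In this section $h=\infty$ and $s_0=2k+2$. We first show that a bound on the surface alone controls the whole solution on finite time intervals. The data need not be small or symmetric.

\begin{lem}\label{lem:apriori}
Let $(\eta,u)$ be a regular solution on $[0,T]$ with $\eta(0)=0$, $\|u(0)\|_{H^{k+1}}\le K$ and $\sup_{t\le T}\|\eta\|_{H^{s_0}}\le K$. Then
$$
\sup_{t\le T}\big(\|\p_t\eta\|_{H^k}+\|u\|_{H^k(\calD_t)}+\|\nabla P\|_{L^2(\calD_t)}\big)
$$
is bounded in terms of $K,T,g,\sigma$ only.
\end{lem}

\begin{proof}
In this proof the constants depend on $K,g,\sigma$. Proposition \ref{prop:cons} and Lemma \ref{lem:ell} give
$$
\|u\|_{L^2}+\|\omega\|_{L^2\cap L^\infty}+\|\p_t\eta\|_{H^{-1/2}}\lesssim1,\qquad B\lesssim1+\sup_{t\le T}\|\p_t\eta\|_{H^2}^2<\infty.
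$$
We also have $A_j\lesssim2^{-(2k+2)j}$, and $\|\p_t\eta(0)\|_{H^{k+1/2}}\lesssim1$ by the trace theorem. Lemma \ref{lem:LK} then shows that $Y:=\sup_{t\le T}\|\p_t\eta\|_{H^k}$ is finite and satisfies
$$
Y\lesssim1+B^{1/2}\lesssim1+\sup_{t\le T}\|\p_t\eta\|_{H^2}\lesssim1+Y^{5/(2k+1)}.
$$
The last step is interpolation between $H^{-1/2}$ and $H^k$. Hence $Y\lesssim1$, and \eqref{est:ell2} bounds $\|\nabla P\|_{L^2}$.

The rest is the classical two-dimensional argument. Both the surface and the boundary data of the stream function are now controlled. Local elliptic estimates, and their logarithmic form (see \cite{Fer}), give
$$
\|u\|_{H^k}\lesssim1+\|\omega\|_{H^{k-1}},\qquad\|\nabla u\|_{L^\infty}\lesssim\log\big(2+\|\omega\|_{H^{k-1}}\big).
$$
Since $\calD_t$ moves with the fluid, the energy estimate for $\p_t\omega+u\cdot\nabla\omega=0$ has no boundary terms. With the Gagliardo--Nirenberg inequality it reads
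$$
\frac d{dt}\|\omega\|_{H^{k-1}}\lesssim\|\nabla u\|_{L^\infty}\|\omega\|_{H^{k-1}}+\|\omega\|_{L^\infty}\|u\|_{H^k}.
$$
Gr\"onwall's inequality for $\log(2+\|\omega\|_{H^{k-1}})$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Fix integers $s\ge s_0$ and $J\ge1$, and a rational $\gamma$ with $0\le\gamma<s/10-1$. Let $\calG\subset\calX$ be the set of initial velocities which have a global regular solution with
\begin{equation}\label{def:G}
\|\eta(t)\|_{H^s}\le J(1+t)^\gamma\qquad\text{for all }t\ge0.
\end{equation}
There are countably many such sets, so by Baire's theorem it suffices to show that each is nowhere dense.

Suppose that the closure of $\calG$ contains a neighborhood of some $u_*$. The Sobolev norms are invariant under horizontal translations. Hence, for all small $\eps$ and all $n\in\mathbb N$, this neighborhood contains the field $u_*+\eps v_0(x_1-n,x_2)$. Fix such an $\eps$ which is below the threshold of Theorem \ref{thm:main} for $M=1$ and satisfies
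\begin{equation}\label{est:choice}
J(1+T_\eps)^\gamma<c_s\,\eps^{1-s/10}.
\end{equation}
This is possible because $\gamma<s/10-1$.

For each $n$, choose an element of $\calG$ within distance $1/n$ of $u_*+\eps v_0(x_1-n,x_2)$ in $H^{k+1}$. Translate its solution by $n$ to the left, and call the result $(\eta^n,u^n,P^n)$. The fields $u^n(0)$ are bounded in $H^{k+1}$ and converge locally to $\eps v_0$, because the translates of $u_*$ converge locally to zero. Each $\eta^n$ satisfies \eqref{def:G}, so Lemma \ref{lem:apriori} applies on $[0,T_\eps]$ uniformly in $n$.

Pull $u^n$ and $P^n$ back to $\R^2_-$ by the map $(x_1,x_2)\mapsto(x_1,x_2+\eta^n)$. The velocities are bounded in $L^\infty_tH^k$, and by \eqref{eq:euler} their time derivatives are bounded in $L^\infty_tL^2$. The pressures have gradients bounded in $L^\infty_tL^2$ and bounded traces $g\eta^n+\sigma\kappa^n$. By the Arzel\`a--Ascoli and Rellich theorems, a subsequence of the surfaces and velocities converges in $C([0,T_\eps];H^{k-1})$ on bounded sets. Along a further subsequence, the pressures converge weak-$*$ in $L^\infty_tH^1$ on bounded sets.

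These convergences allow us to pass to the limit in \eqref{eq:euler}--\eqref{eq:bc}, and the global bounds persist by lower semicontinuity. The limit is a regular solution on $[0,T_\eps]$ with flat initial surface and initial velocity $\eps v_0$, and it satisfies
$$
\sup_{t\le T_\eps}\|\eta(t)\|_{H^s}\le J(1+T_\eps)^\gamma.
$$
By \eqref{est:choice}, this contradicts \eqref{est:mains}.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AD} T. Alazard and J.-M. Delort. Global solutions and asymptotic behavior for two dimensional gravity water waves. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 1149--1238.

\bibitem{AS} T. Alazard and A. R. Said. Generic small-scale creation in the two-dimensional Euler equation. arXiv:2603.13079.

\bibitem{AM} D. G. Andrews and M. E. McIntyre. An exact theory of nonlinear waves on a Lagrangian-mean flow. \emph{J. Fluid Mech.} 89 (1978), 609--646.

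\bibitem{BMM} M. Berti, A. Maspero and F. Murgante. Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence. arXiv:2212.12255.

\bibitem{CL} A. Castro and D. Lannes. Well-posedness and shallow-water stability for a new Hamiltonian formulation of the water waves equations with vorticity. \emph{Indiana Univ. Math. J.} 64 (2015), 1169--1270.

\bibitem{CS} D. Coutand and S. Shkoller. Well-posedness of the free-surface incompressible Euler equations with or without surface tension. \emph{J. Amer. Math. Soc.} 20 (2007), 829--930.

\bibitem{DIP} Y. Deng, A. D. Ionescu and F. Pusateri. On the wave turbulence theory of 2D gravity waves, I: deterministic energy estimates. arXiv:2211.10826.

\bibitem{Fer} A. B. Ferrari. On the blow-up of solutions of the 3-D Euler equations in a bounded domain. \emph{Comm. Math. Phys.} 155 (1993), 277--294.

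\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.

\bibitem{GP} D. Ginsberg and F. Pusateri. Long time regularity for 3d gravity waves with vorticity. Preprint, 2024.

\bibitem{Hu} Z. Hu. Exponential vorticity Hessian growth in capillary liquid drop in two dimensions. arXiv:2506.11414.

\bibitem{HLY} Z. Hu, C. Luo and Y. Yao. Small scale creation for 2D free boundary Euler equations with surface tension. \emph{Ann. PDE} 10 (2024).

\bibitem{IT16} M. Ifrim and D. Tataru. Two dimensional water waves in holomorphic coordinates II: global solutions. \emph{Bull. Soc. Math. France} 144 (2016), 369--394.

\bibitem{IT19} M. Ifrim and D. Tataru. Two-dimensional gravity water waves with constant vorticity I: cubic lifespan. \emph{Anal. PDE} 12 (2019), 903--967.

\bibitem{ITT} T. Iguchi, N. Tanaka and A. Tani. On a free boundary problem for an incompressible ideal fluid in two space dimensions. \emph{Adv. Math. Sci. Appl.} 9 (1999), 415--472.

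\bibitem{IP15} A. D. Ionescu and F. Pusateri. Global solutions for the gravity water waves system in 2d. \emph{Invent. Math.} 199 (2015), 653--804.

\bibitem{IP19} A. D. Ionescu and F. Pusateri. Long-time existence for multi-dimensional periodic water waves. \emph{Geom. Funct. Anal.} 29 (2019), 811--870.

\bibitem{KS} A. Kiselev and V. \v Sver\'ak. Small scale creation for solutions of the incompressible two-dimensional Euler equation. \emph{Ann. of Math.} 180 (2014), 1205--1220.

\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante and S. Terracina. Transfer of energy for pure-gravity water waves with constant vorticity. arXiv:2604.08343.

\bibitem{OT02} M. Ogawa and A. Tani. Free boundary problem for an incompressible ideal fluid with surface tension. \emph{Math. Models Methods Appl. Sci.} 12 (2002), 1725--1740.

\bibitem{OT03} M. Ogawa and A. Tani. Incompressible perfect fluid motion with free boundary of finite depth. \emph{Adv. Math. Sci. Appl.} 13 (2003), 201--223.

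\bibitem{SZ} J. Shatah and C. Zeng. Local well-posedness for fluid interface problems. \emph{Arch. Ration. Mech. Anal.} 199 (2011), 653--705.

\bibitem{Su} Q. Su. Long time behavior of 2D water waves with point vortices. \emph{Comm. Math. Phys.} 380 (2020), 1173--1266.

\bibitem{Tu} Y. Tu. Small scale creation in 2D gravity-capillary water waves with vorticity. arXiv:2604.19380.

\bibitem{Wu} S. Wu. Almost global wellposedness of the 2-D full water wave problem. \emph{Invent. Math.} 177 (2009), 45--135.

\bibitem{ZZ} P. Zhang and Z. Zhang. On the free boundary problem of three-dimensional incompressible Euler equations. \emph{Comm. Pure Appl. Math.} 61 (2008), 877--940.

\bibitem{Z15} A. Zlato\v s. Exponential growth of the vorticity gradient for the Euler equation on the torus. \emph{Adv. Math.} 268 (2015), 396--403.

\bibitem{Z25} A. Zlato\v s. Maximal double-exponential growth for the Euler equation on the half-plane. arXiv:2507.04198.

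\end{thebibliography}
\end{document}
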